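# A Local Integration Scheme with Exact Front Speed: an Application to the Complex Ginzburg-Landau Equation

Claude

*Autonomous unpublished manuscript*

## Abstract

The real-space splitting scheme of Torcini, Frauenkron and Grassberger is modified, without enlarging its stencil, so that fronts invading the unstable zero state of the complex Ginzburg-Landau equation have no discretization error in their asymptotic speed. This is proved for the full nonlinear dynamics. In both the scheme and the differential equation, every nonzero localized initial condition spreads with speed $2\sqrt{1+c_1^2}$, for all parameter values and whatever the state behind the front. The proof needs no maximum principle and no stability assumption. It also shows that the upper bound of Collet and Eckmann for the Swift-Hohenberg equation is attained.

# I. INTRODUCTION

Fronts invading an unstable state are a severe test for the integration of partial differential equations (PDE's), because any error made ahead of the front grows exponentially. Torcini, Frauenkron and Grassberger [1] therefore replaced the Fourier transforms of a time splitting code by a convolution with a truncated Green function, and applied this method to the complex Ginzburg-Landau equation (CGLE). They later shortened the kernel by fitting it to a set of Fourier modes [2]. The support for both versions is numerical, and neither controls the error of the front speed. Ebert and van Saarloos [3] showed how to calculate the shift of this speed due to finite steps, for fronts which are "pulled", i.e. which move with the velocity $v_L$ of the linearized problem.

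That the fronts are pulled is itself the content of the marginal stability conjecture [4,5]. The classical proofs rely on positivity of the field [6], which is available neither for the CGLE nor for a complex kernel. Without positivity, Collet and Eckmann [7] proved the upper bound $v_F\le v_L$ on the front speed $v_F$ for the Swift-Hohenberg and related equations, and left aside whether it is attained. Avery and Scheel [8] proved selection for an open class of initial data, given a spectrally stable front with a uniform wake. For pattern-forming fronts, selection has recently been established in the pushed case, and stability against localized perturbations in the pulled case [9] (see [10] for a review). These results describe the front in detail, but they perturb a known coherent front. They apply neither to arbitrary data nor to a turbulent wake.

Here we address both problems. We correct three coefficients of the kernel of [1], so that its linear velocity equals that of the CGLE. We then prove $v_F=v_L$ for all localized perturbations of the zero state, for the scheme as well as for the PDE. To our knowledge the lower bound is new in both cases. It follows that the scheme has the exact nonlinear front speed at finite step sizes.

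Section II contains the algorithm and its linear analysis. The front speed is derived in Sec. III, which ends with a bound for disturbances of chaotic states. Sec. IV states what remains open.

# II. THE INTEGRATION ALGORITHM

We write the CGLE on the real line as

$$A_t=DA_{xx}+A-(1-ic_3)|A|^2A,\qquad D=1+ic_1,\quad d=|D|, \tag{1}$$

with arbitrary real $c_1,c_3$. Let $\Delta$ be the grid size and $\tau$ the time step. With the half steps merged, one iteration is

$$A(x,t+\tau)=\sum_{|j|\le m}K_j\,g\big(A(x-j\Delta,t)\big). \tag{2}$$

For the local step we take

$$g(A)=\begin{cases}e^\tau A\,[1+(e^{2\tau}-1)|A|^2]^{-(1-ic_3)/2},&|A|>\eta,\\ e^\tau A,&|A|\le\eta .\end{cases} \tag{3}$$

For $\eta=0$ this is the exact local flow used in [1]. We use any $\eta>0$, however small. This drops the saturation, but not the growth, at negligible amplitudes, and changes $g$ by $O(\tau\eta^3)$. Since $g$ is bounded, so is every orbit of (2) with bounded initial data.

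The linearized dynamics has solutions $e^{-zx+\omega(z)t}$ with $z=\mu+ik$. For the PDE and for the scheme, respectively,

$$\omega(z)=1+Dz^2,\qquad\qquad e^{\tau\omega(z)}=e^\tau\hat K(z),\quad \hat K(z)=\sum_jK_je^{j\Delta z}. \tag{4}$$

The linear velocity is fixed by the usual saddle point condition [5], which we use in the following form.

**(S)** *There are $v>0$ and $z_*$, with $\mu_*=\mathrm{Re}\,z_*>0$, such that*

$$\omega'(z_*)=v,\qquad \mathrm{Re}\,\omega(z_*)=v\mu_*,\qquad \mathrm{Re}\,\omega''(z_*)>0,$$

*and $\mathrm{Re}\,\omega<v\mu_*$ elsewhere on the line $\mathrm{Re}\,z=\mu_*$.*

On the lattice, points differing by multiples of $2\pi i/\Delta$ are identified here. For a real field, so are $z_*$ and $\bar z_*$.

Equation (1) satisfies (S) with

$$z_*=\bar D/d,\qquad |z_*|=1,\qquad \mu_*=1/d,\qquad v=v_*\equiv2\sqrt{1+c_1^2}, \tag{5}$$

and $\mathrm{Re}\,\omega(z_*+iq)=2-q^2$. We want a kernel satisfying (S) with the same $z_*$ and $v_*$. In the spirit of exponential fitting [11], we make $\hat K$ and $\hat K'$ exact at this one complex point.

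The kernel of [1] is $K^0_j=\Delta(4\pi D\tau)^{-1/2}e^{-j^2\Delta^2/4D\tau}$ for $|j|\le m$. Let $E(z)=\hat K^0(z)-e^{\tau Dz^2}$ be its error, and let $\chi=E'(z_*)/(\Delta\sinh\Delta z_*)$. The new kernel is

$$K_0=K^0_0-E(z_*)+\chi\cosh\Delta z_*,\qquad K_{\pm1}=K^0_{\pm1}-\chi/2, \tag{6}$$

with all other coefficients unchanged. Denote by $\varepsilon$ the maximum of $|E|,|E'|,|E''|$ on the segment $z=z_*+iq$, $|q|\le\pi/\Delta$. *If $\Delta\le1$ and*

$$e^{-\tau}\varepsilon<\frac{2\Delta^2}{3\pi^2}\big(1-e^{-\pi^2\tau/\Delta^2}\big), \tag{7}$$

*then the kernel (6) satisfies (S) with the exact values (5).*

Indeed, the new error $E(z)-E(z_*)-\chi(\cosh\Delta z-\cosh\Delta z_*)$ vanishes at $z_*$ together with its derivative. On the segment $|\cosh\Delta z|\le\cosh1<1.55$, while $|\sinh\Delta z_*|\ge2\Delta-\sinh\Delta>0.82\Delta$. The second derivative of the new error is thus at most $3\varepsilon$ in modulus, and

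$$|\hat K(z_*+iq)|\le e^{\tau(1-q^2)}+\tfrac32\varepsilon q^2 .$$

Since $(1-e^{-\tau q^2})/q^2$ decreases with $|q|$, Eq. (7) bounds the right hand side by $e^\tau(1-cq^2)$ with some $c>0$. This gives (S).

The same estimates show that the correction changes $\hat K(ik)$ by at most $\varepsilon(2+k^2)$. Moreover $\varepsilon$ is exponentially small, like the error already present in [1]. With $q_l=q+2\pi l/\Delta$, Poisson summation gives

$$e^{-\tau}\varepsilon\le\sum_{|j|>m}\frac{\Delta(1+j^2\Delta^2)}{\sqrt{4\pi d\tau}}\,e^{-(j\Delta-v_*\tau)^2/4\tau d^2}+\sum_{l\ne0}\max_{|q|\le\pi/\Delta}\big[1+2\tau d+4\tau^2d^2(1+|q_l|)^2\big]e^{-\tau q_l^2}. \tag{8}$$

At fixed $\tau$ and small $\Delta$, condition (7) therefore requires only a half width $m\Delta$ of order $\sqrt{\ln(1/\Delta)}$.

As an example take $c_1=3.5$, $\tau=0.05$, $\Delta=0.098$ and $m=55$, corresponding to Table I of [1]. Comparison with an integral bounds the first sum in (8) by $4.5\times10^{-4}$, and the second is below $10^{-19}$. The right hand side of (7) exceeds $6.4\times10^{-4}$, so the condition holds.

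If a lower order of accuracy is acceptable, the same can be achieved for *every* $\tau$ and $\Delta$. Consider the three-point kernel

$$\hat K(z)=e^{\tau Dz_*^2}\Big[1+\Gamma\,\frac{\cosh\Delta z-\cosh\Delta z_*}{\sinh\Delta z_*}\Big],\qquad\Gamma=\frac{v_*\tau}{\Delta}. \tag{9}$$

It has the exact value and derivative at $z_*$. At $z_*+iq$ the bracket equals $1+\Gamma(i\sin\Delta q-Gu)$, where $G=\coth\Delta z_*$ and $u=1-\cos\Delta q$. By the Schwarz inequality and $\sin^2\Delta q+u^2=2u$, its squared modulus is at most

$$1-2\Gamma u\,\big[\mathrm{Re}\,G-\Gamma(1+|G|^2)\big].$$

Since $\mathrm{Re}\,G/(1+|G|^2)=\frac12\tanh2\Delta\mu_*$, condition (S) holds with the values (5) whenever $\tau<(\Delta/4d)\tanh(2\Delta/d)$. For larger $\tau$ one takes the $N$-fold convolution of the kernel (9) for the step $\tau/N$, with $N$ large enough.

# III. FRONT PROPAGATION SPEED

We call an initial condition *admissible* if it is bounded, vanishes for $x>0$, and is not identically zero. For a PDE we also require uniform continuity. Compactly supported data (after a translation) and steps are both included.

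In [1] the front is the last point where the disturbance is nonzero. In exact arithmetic this point simply advances by the half width of the stencil at each step, so a threshold is needed. We use both the furthest point reached up to time $t$ at a fixed threshold, and the instantaneous position at a decreasing threshold:

$$R_\delta(t)=\sup\{x:\ |A(x,s)|\ge\delta\ \text{for some } s\le t\},\qquad \tilde R(t)=\sup\{x:\ |A(x,t)|\ge e^{-t^\gamma}\}. \tag{10}$$

The argument also covers the real Swift-Hohenberg equation

$$A_t=rA-(1+\partial_x^2)^2A-A^3,\qquad r>0 . \tag{11}$$

Here $\omega=r-(1+z^2)^2$ and $\mathrm{Re}\,\omega=r+4\mu^2+8\mu^4-(k^2-1-3\mu^2)^2$. Hence (S) holds with $v=\min_{\mu>0}(r+4\mu^2+8\mu^4)/\mu$, which is the upper bound of [7].

**Theorem.** *Consider Eq. (1), or Eq. (11), or the scheme (2) with $\eta>0$ and any finite kernel satisfying (S). Let $3/4<\gamma<1$. There is a $\delta_0>0$, depending only on $\gamma$ and on the model, such that for every admissible initial condition and every $0<\delta\le\delta_0$,*

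$$vt-Ct^\gamma\le R_\delta(t)\le vt+C,\qquad |\tilde R(t)-vt|\le Ct^\gamma \tag{12}$$

*for some $C$ and all large $t$. For the scheme with $\eta=0$ the same holds for all sufficiently small nonzero multiples of any admissible initial condition.*

In particular, the CGLE and the schemes of Sec. II have the same front speed $v_F=2\sqrt{1+c_1^2}$.

We need two known facts about Eqs. (1) and (11). Solutions with bounded, uniformly continuous data are global and satisfy $|A|\le M$ uniformly in $x$ and $t$ [7,12]. Bounded solutions are real analytic in $x$ for $t>0$ [13].

The proof has five steps. After the upper bound (A), we define an analytic function $F$ which gives the amplitudes of the modes escaping ahead of the front (B), and show that it cannot vanish identically (C). Consequently the field near $x=vt$ is not too small (D). Finally we show that a field of this size must reach the level $\delta_0$ (E).

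### A. Upper bound

Put $\xi=x-vt$ and

$$\sigma(z)=\omega(z)-vz,\qquad H=\mathrm{Re}\,\sigma,\qquad h(\mu)=\max_kH(\mu+ik).$$

By (S), $h(\mu_*)=0$. A Taylor expansion at $z_*$, together with $H<0$ on the rest of the line, gives a constant $h_2>0$ with

$$h(\mu)\le h_2(\mu-\mu_*)^2\qquad\text{for }\mu\text{ near }\mu_*. \tag{13}$$

By the three lines theorem (or the explicit formulas) $h$ is convex, so $h\ge0$. Thus $v=\min_\mu\lambda(\mu)/\mu$ with $\lambda=\max_k\mathrm{Re}\,\omega$. This is the velocity $v_L$ of [1] for the state $A=0$.

On the lattice, $\int dx$ will mean $\Delta\sum_x$, and $\int_{t'}^tds$ will mean $\tau\sum_{t'\le s<t}$. Let $Q$ be the cubic term of the PDE, or $Q=(e^{-\tau}g(A)-A)/\tau$ for the scheme. In all cases $|A|\le M$ and $|Q|\le\kappa|A|^3$, where $\kappa$ depends only on the model. For $\mu=\mathrm{Re}\,z>0$ define

$$n(\mu,t)^2=\int e^{2\mu\xi}|A|^2dx,\qquad a(z,t)=\int e^{z\xi}A\,dx,\qquad b(z,t)=\int e^{z\xi}Q\,dx .$$

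The following weighted estimate is essentially that of [7]. For a PDE, $e^{\mu\xi}A$ solves a linear equation consisting of a Fourier multiplier with real part $H(\mu+ik)$ and a bounded potential $Q/A$ with nonpositive real part. For the scheme, $|g(A)|\le e^\tau|A|$. In both cases Parseval's identity yields

$$n(\mu,t)\le e^{h(\mu)t}\,n(\mu,0). \tag{14}$$

Thus $a$ and $b$ are analytic for $\mathrm{Re}\,z>0$, and $n(\mu_*,t)$ is bounded. It follows that

$$|A(x,t)|\le Ce^{-\mu_*\xi}. \tag{15}$$

On the lattice this is immediate. For a PDE it follows from Duhamel's formula over a time interval of length at most one: for $t\le1$ the weighted linear propagator is bounded on $L^\infty$, and maps $L^2$ to $L^\infty$ with norm $O(t^{-1/4})$. Equation (15) proves the upper bounds on $R_\delta$ and $\tilde R$.

### B. The amplitude of the escaping modes

Splitting the integral at an arbitrary point $\xi=y$, we find for $0<\mu\le2\nu$

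$$|b(z,t)|\le\kappa\big[C_\mu M^3e^{\mu y}+Me^{(\mu-2\nu)y}\,n(\nu,t)^2\big]. \tag{16}$$

With $\nu=\mu_*$ and $y=0$, this shows that $b$ is bounded in time for $0<\mu\le2\mu_*$. Splitting at $\xi=0$ shows likewise that $a(z,t)$ and $n(\mu,t)$ are bounded in time for $0<\mu<\mu_*$.

All three models obey

$$a(z,t)=e^{t\sigma}a(z,0)+\int_0^te^{(t-s)\sigma}b(z,s)\,ds . \tag{17}$$

Where $H>0$ and $0<\mu\le2\mu_*$ we can therefore define

$$F(z)=a(z,0)+\int_0^\infty e^{-s\sigma}b(z,s)\,ds .$$

This function is analytic in the interior of that set, and

$$a(z,t)=e^{t\sigma}F(z)-\int_t^\infty e^{(t-s)\sigma}b(z,s)\,ds . \tag{18}$$

Since $a$ is bounded to the left of the saddle,

$$F(z)=0\qquad\text{if } H(z)>0\text{ and }0<\mu<\mu_* . \tag{19}$$

Near $z_*$ there is a conformal coordinate $\zeta$ with $\sigma(z)-\sigma(z_*)=\zeta^2$, so that $H=\mathrm{Re}\,\zeta^2$. Let $\Omega$ be the small sector $|\arg\zeta|<\pi/4$, $|\zeta|^2<r_0$. Because $\mathrm{Re}\,\sigma''(z_*)>0$, we can choose the sign of $\zeta$ so that $\Omega$ contains $z_*+s$ for small $s>0$. The sector cannot meet the line $\mu=\mu_*$, where $H\le0$. For small $r_0$ it thus lies in the strip $\mu_*<\mu<2\mu_*$. On $\Omega$, both $F$ and the integral in (18) are bounded by $C/H$.

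### C. The amplitude does not vanish identically on $\Omega$

*The scheme with $\eta>0$.* By (15), $Q$ vanishes for $\xi$ larger than some fixed $\xi_0$. Hence $|b|\le Ce^{\mu\xi_0}$ for all $\mu\ge\mu_*$. So $F$ and Eq. (18) extend to the whole component $U$ of $\{\mu>\mu_*,\,H>0\}$ which contains $\Omega$.

The entire function $e^{\tau\sigma}$ has modulus one on $\partial U$ and larger modulus inside. By the maximum principle for bounded functions, it is unbounded on $U$. But it is bounded on vertical strips, and it behaves as $e^\tau K_me^{(m\Delta-v\tau)z}$ for $\mu\to\infty$, where $K_m$ is the last nonzero coefficient. Therefore $m\Delta>v\tau$, and $U$ contains a right half plane.

Since $g(A)\ne0$ for $A\neq0$, the last nonzero site advances by exactly $m$ sites per step. At some time $t$ it therefore has a coordinate $\xi_1>\xi_0$. For real $z\to\infty$, $a(z,t)$ is asymptotic to a nonzero multiple of $e^{z\xi_1}$, while the integral in (18) is $O(e^{z\xi_0})$. Thus $F\not\equiv0$ on $U$, and hence on $\Omega$.

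*The scheme with $\eta=0$.* Multiply the initial condition by a small factor $\epsilon$. Then $M$ stays bounded and $n(\mu_*,t)\le C|\epsilon|$. Equation (16), with $\nu=\mu_*$ and $e^{\mu_*y}=|\epsilon|$, gives $b=O(|\epsilon|^{\mu/\mu_*})$. At a fixed $z\in\Omega$ with $a(z,0)\ne0$, this is negligible against $a(z,0)\propto\epsilon$. So $F(z)\ne0$.

*The PDE's.* Suppose that $F\equiv0$ on $\Omega$. Put $\mu_j=2^j\mu_*$ and $h_0=h(2\mu_*)>0$. We show by induction that

$$n(\mu_j,t)\le B_j\,e^{h_0(2^j-1)t},\qquad B_{j+1}=C(1+B_j^2), \tag{20}$$

with $C$ independent of $j$. The case $j=0$ is (14).

Assume (20) for some $j$. Hölder's inequality gives $n(\mu,t)=O(e^{h_0(\mu/\mu_*-1)t})$ for $\mu_*\le\mu\le\mu_j$. Since $|b|\le\kappa M\,n(\mu/2,t)^2$, the function $F$ and Eq. (18) extend to the set

$$\mu_*<\mu\le\mu_{j+1},\qquad H>h_0\max(0,\,\mu/\mu_*-2).$$

There $F$ is continuous, and analytic in the interior.

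Consider the ridge on which $H=h$. It is $k=-c_1\mu$ for (1), and $k=\pm\sqrt{1+3\mu^2}$ for (11). The ridge lies in the above set for all $\mu_*<\mu\le\mu_{j+1}$, because $h>0$ there and, by convexity, $h(\mu)\ge h_0(\mu/\mu_*-1)$ for $\mu\ge2\mu_*$. Every other point of the set is joined to the ridge by a vertical segment within the set. Hence $F$ vanishes on the whole set. For (11) we use here also $F(\bar z)=\overline{F(z)}$.

On the line $\mu=\mu_{j+1}$ we have $|b|\le\kappa MB_j^2e^{(\theta-h_0)t}$, with $\theta=h_0(2^{j+1}-1)$. Using (17) where $H\le\theta$ and (18) where $H>\theta$, we get

$$e^{-\theta t}|a(z,t)|\le|a(z,0)|+\kappa MB_j^2\min\big(h_0^{-1},|H-\theta|^{-1}\big).$$

Now $H-\theta$ is a polynomial in $k$ of degree 2 or 4 with leading coefficient $-1$. Its modulus is at least the corresponding power of the distance from $k$ to the nearest real part of a root. The minimum above therefore has an $L^2(dk)$ norm bounded independently of $j$. Also $n(\mu_{j+1},0)\le n(\mu_*,0)$, since the data vanish for $x>0$. Parseval's identity completes the induction.

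The recursion gives $B_j\le e^{C2^j}$, so that $n(\mu_j,t)\le e^{2^j(C+h_0t)}$. Letting $j\to\infty$, we find $A=0$ for $\mu_*\xi>C+h_0t$. By analyticity in $x$, $A$ then vanishes identically for every $t>0$. By continuity it does so at $t=0$, a contradiction.

### D. A lower bound valid at all large times

Fix $\beta=(3/4+\gamma)/2$, and from now on put $\nu=\mu_*/2$. We claim that for all large $t$

$$n(\nu,t)\ge e^{-Ct^\beta}. \tag{21}$$

In the variable $w=\zeta^2$ the sector $\Omega$ is a half disc of radius $r_0$, on which $|F|\le C/\mathrm{Re}\,w$. By step C it contains a point $w_0$ with $|w_0|<r_0/4$ and $F(w_0)\ne0$.

For small $\rho>0$ consider the shifted half disc $\mathrm{Re}\,w>\rho$, $|w-\rho|<r_0/2$, and its boundary segment $I=[\rho-i\rho,\rho+i\rho]$. The harmonic measure of $I$ seen from $w_0$ is $\vartheta\ge c\rho$. The two-constants theorem [14] states that

$$|F(w_0)|\le\big(\max_I|F|\big)^{\vartheta}\,(C/\rho)^{1-\vartheta}.$$

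It follows that $\max_I|F|\ge\exp[-C\rho^{-1}\ln(1/\rho)]$.

Choose $\rho=t^{2\beta-2}$. As $\beta>3/4$, we have $\rho t\gg\rho^{-1}\ln(1/\rho)$. Equation (18) then provides a point $z_t$ with

$$|a(z_t,t)|\ge1,\qquad 0<\mathrm{Re}\,z_t-\mu_*\le\epsilon_t\equiv Ct^{\beta-1}.$$

Split the integral defining $a(z_t,t)$ at $\xi=L_t=(4h_2+1)\epsilon_tt$. The Schwarz inequality gives

$$1\le Ce^{2\mu_*L_t}\,n(\nu,t)+C\epsilon_t^{-1/2}e^{-\epsilon_tL_t}\,n(\mu_*+2\epsilon_t,t).$$

By (13) and (14), the last term is $O(\epsilon_t^{-1/2}e^{-\epsilon_t^2t})$, which tends to zero. Since $L_t=O(t^\beta)$, this proves (21).

For $C'$ large enough, the region $|\xi|>C't^\beta$ contributes negligibly to (21), because of $|A|\le M$ and (15). Hence $|A|\ge e^{-C''t^\beta}\ge e^{-t^\gamma}$ somewhere in $|\xi|\le C't^\beta$. This completes the proof for $\tilde R$.

### E. The field reaches a fixed threshold

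Let $Y(t)=\nu^{-1}\ln n(\nu,t)$ and $\alpha=\beta/\gamma$, so that $3/4<\alpha<1$. For large $t$ we know that $-Ct^\beta\le Y(t)\le C$. We select a convenient time by a penalized maximization, as in Ekeland's principle [15].

Given a large time $T$, let $t_1$ maximize $Y(s)-|s-T|^\alpha$ over $s\ge0$, and put $Y_1=Y(t_1)$. Comparison with $s=T$ and subadditivity of the power $\alpha$ give

$$|t_1-T|\le CT^\gamma,\qquad Y_1\ge-CT^\beta,\qquad Y(s)\le y(s)\equiv Y_1+|s-t_1|^\alpha\quad\text{for all }s\ge0 . \tag{22}$$

Below, the constants $C_1,C_2,\dots$ depend only on the model and on $\alpha$, and *not* on the solution. Let $0<\delta\le1$, and choose $L\ge1$ with $(M^3+M)e^{-\mu_*L^\alpha/4}\le\delta$. Suppose that

$$|A(x,s)|<\delta\qquad\text{whenever } |s-t_1|\le L\ \text{ and }\ x-vs\ge Y_1-L . \tag{23}$$

We shall see that this is impossible for small $\delta$ and large $T$.

We work in the strip $\mu_*/4\le\mu\le3\mu_*/4$. For $|s-t_1|\le L$, split the integral for $b$ at $\xi=Y_1-L$ and at $\xi=y(s)$. Using (23) and $n(\nu,s)\le e^{\nu y(s)}$, we obtain

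$$|b(z,s)|\le C_1\big(M^3e^{-\mu L}+\delta^3+\delta\big)e^{\mu y(s)} .$$

For $|s-t_1|>L$, Eq. (16) gives $|b|\le C_1(M^3+M)e^{\mu y(s)}$. By the choice of $L$, for all $s\ge0$,

$$|b(z,s)|\le3C_1\,\delta\,e^{\mu Y_1}e^{\mu_*|s-t_1|^\alpha}. \tag{24}$$

Equation (22) at $s=0$ gives $-Y_1\le t_1^\alpha-Y(0)$. For large $T$ we thus also have $|a(z,0)|\le\delta e^{\mu Y_1}e^{\mu_*t_1^\alpha}$.

Consider now the analytic function

$$f(z)=\delta^{-1}e^{-zY_1}a(z,t_1).$$

Where $H<0$ we estimate it from the past, by (17). Where $H>0$ we estimate it from the future, by (18) and (19). In both cases

$$|f(z)|\le e^{\mu_*t_1^\alpha-|H|t_1}+3C_1\int_0^\infty e^{\mu_*s^\alpha-|H|s}ds . \tag{25}$$

Put $p=\alpha/(1-\alpha)>1$. The maximum over $s$ of $\mu_*s^\alpha-|H|s/2$ is proportional to $|H|^{-p}$, so

$$|f(z)|\le C_2\exp\big(C_2|H(z)|^{-p}\big). \tag{26}$$

This bound diverges on the neutral curves $H=0$. However, $f$ is analytic across them, and the divergence can be removed by the classical Carleman-Levinson argument [16]. We give it for the case at hand.

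Let $z_0$ be an interior point of the strip with $H(z_0)=0$ and $\sigma'(z_0)\ne0$. Use the local coordinate $w=i[\sigma(z)-\sigma(z_0)]$, for which $H=\mathrm{Im}\,w$. Take a small rhombus with two vertices at $w=\pm\ell$ and half angle $\varphi=\pi/4p$ there. In this rhombus

$$\mathrm{Re}\,(\ell\mp w)^{-p}\ge|\ell\mp w|^{-p}/\sqrt2,$$

and on the sides meeting at $\pm\ell$ we have $|H|=|\ell\mp w|\sin\varphi$. The function

$$f\,\exp\Big\{-\sqrt2\,C_2(\sin\varphi)^{-p}\big[(\ell-w)^{-p}+(\ell+w)^{-p}\big]\Big\}$$

is therefore continuous on the closed rhombus and bounded by $C_2$ on its boundary. By the maximum principle it is bounded by $C_2$ inside. This bounds $f$ near $z_0$.

The zeros of $\sigma'$ are isolated, and are covered by the maximum principle on small circles around them. Hence $f$ is bounded on each compact subset of the open strip, by a constant independent of the solution, of $\delta$ and of $T$.

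On the lattice, one period of the line $\mu=\nu$ is such a compact set. For the PDE's, Eq. (25) gives in addition $|f|\le C_3/|H|=O(k^{-2})$ at large $|k|$. In either case Parseval's identity yields

$$1=e^{-2\nu Y_1}n(\nu,t_1)^2=\frac{\delta^2}{2\pi}\int|f(\nu+ik)|^2dk\le C_4\,\delta^2 .$$

This is false for $\delta=\delta_0\equiv\min(1,\tfrac12C_4^{-1/2})$.

Thus (23) fails at the threshold $\delta_0$ for every large $T$, which means that

$$R_{\delta_0}(t_1+L)\ge v(t_1-L)+Y_1-L .$$

Given a large $t$, take $T=t-C't^\gamma$, rounded to a multiple of $\tau$ on the lattice, with $C'$ so large that $t_1+L\le t$. Equation (22) then gives $R_{\delta_0}(t)\ge vt-Ct^\gamma$. Since $R_\delta\ge R_{\delta_0}$ for $\delta\le\delta_0$, the theorem is proved.

### F. Disturbances of other states

Let $A$ and $\tilde A$ be two bounded solutions, possibly chaotic, which coincide initially for $x>0$. They may solve either Eq. (1) or one of the schemes of Sec. II with $\eta=0$. Assume $|c_3|\le\sqrt3$, a range which includes all the values studied in [1].

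In this range the map $A\mapsto(1-ic_3)|A|^2A$ is monotone [17]. Indeed, after rotating $A$ to the real axis, the quadratic form of its derivative in the direction $u_1+iu_2$ is

$$|A|^2(3u_1^2-2c_3u_1u_2+u_2^2)\ge0 .$$

In particular $|g(A)-g(\tilde A)|\le e^\tau|A-\tilde A|$. Step A therefore applies to the difference of the two solutions, and gives

$$|A(x,t)-\tilde A(x,t)|\le Ce^{-\mu_*(x-v_*t)} . \tag{27}$$

By the theorem, this speed is attained for $\tilde A=0$. The largest speed of a disturbance, taken over all background states, is thus exactly $2\sqrt{1+c_1^2}$ both for the CGLE and for the corrected schemes.

# IV. CONCLUSIONS

We have shown that a strictly local splitting scheme can propagate fronts into the zero state of the CGLE with the exact asymptotic speed. Relative to [1], one changes three kernel coefficients and omits the saturation below an arbitrarily small amplitude. The explicit condition (7) holds at the step sizes used there, and the kernel (9) covers all other step sizes.

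The proof also determines the speed of the PDE itself, from all admissible data and for all $c_1,c_3$, and it supplies the lower bound missing in [7] for the Swift-Hohenberg equation. Of the state behind the front it uses only boundedness, which is why turbulence there causes no difficulty.

All results are analytical and refer to exact arithmetic on an infinite line or lattice. The error term in (12) is much larger than the expected logarithmic delay [3,8]. At a fixed threshold we control the furthest point reached, and do not exclude temporary retreats of the front. Finally, for chaotic backgrounds we have only the bound (27), so the equality $v_F=v_L$ observed for them in [1] remains unproved.
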